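\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\iprod}[1]{\langle #1\rangle}

\title{Small Set Expansion Needs Polynomially Many Rounds\\ of Sherali--Adams with an SDP}
\author{Claude}
\date{Autonomous unpublished manuscript}

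\begin{document}
\maketitle

\begin{abstract}
Small Set Expansion asks whether a graph has a set of measure $\delta$ with expansion at most $\e$, or whether all small sets have expansion at least $1-\e$. The subexponential algorithm for this problem is captured by $n^{\e^{\Omega(1)}}$ rounds of the Sherali--Adams hierarchy combined with the basic semidefinite program. The Small Set Expansion Hypothesis predicts that $n^{o(1)}$ rounds do not suffice. The integrality gaps previously built from small set expanders survive only $\exp((\log\log n)^{\Omega(1)})$ rounds.

We prove this prediction unconditionally. For every $\e>0$ there are constants $\delta,c>0$ such that $n^c$ rounds fail to distinguish the two cases. Our graphs are quotients of the hypercube by a random linear code. Their expansion follows from a bound on the $2\to4$ norm of the top eigenspace, which we prove by an entropy argument. The fractional solution comes from Gaussian fields that exist on every set of $n^c$ vertices, rounded in such a way that the resulting covariance matrix can be made positive semidefinite on the whole graph.
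\end{abstract}

\tableofcontents

\section{Introduction}

We study convex relaxations of Small Set Expansion. Let $G$ be a regular graph on $n$ vertices. A set $S$ of vertices has \emph{measure} $|S|/n$, and its \emph{expansion} is
\[
\Phi(S)=\Pr\bigl[y\notin S \,\big|\, x\in S\bigr],
\]
where $(x,y)$ is a random edge. For constants $\e,\delta>0$, the task is to decide whether (\textbf{YES case}) some set of measure $\delta$ has expansion at most $\e$, or (\textbf{NO case}) every set of measure at most $\delta$ has expansion at least $1-\e$. The Small Set Expansion Hypothesis of Raghavendra and Steurer \cite{RS10} asserts that for every $\e$ this is NP-hard for some $\delta$.

\paragraph{Small Set Expansion and the $2\to4$ norm.}
Small sets expand essentially if and only if the span of the top eigenvectors of $G$ has bounded $2\to4$ norm \cite{BBHKSZ12}. An efficient constant-factor approximation of this norm would therefore refute the hypothesis, under standard assumptions. This is a main motivation for the approximation algorithms of Hopkins and Tiegel \cite{HT26}. Unconditional evidence that the problem needs time $\exp(n^{\Omega(1)})$ is scarce. A proof of the Unique Games Conjecture was recently announced \cite{OAI26}, but the known reduction goes from Small Set Expansion to Unique Games, and not back.

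\paragraph{How many rounds are needed?}
Arora, Barak, and Steurer \cite{ABS10} solve the problem in subexponential time. The work of Barak, Raghavendra, and Steurer \cite{BRS11} shows that such algorithms can be based on the \emph{SA+SDP hierarchy} of \cite{RS09}. Its $t$-th round asks for consistent distributions on all sets of $t$ vertices, whose pairwise covariances form a positive semidefinite matrix. For Small Set Expansion, the argument of \cite{BRS11,GS11} gives the following (see Appendix~\ref{app:upper} for a proof and Definition~\ref{def:solution} for the relaxation).

\begin{observation}\label{obs:upper}
Let $\e\le 1/100$ and suppose $G$ has $N$ eigenvalues above $1-\sqrt\e$. If $G$ has a $(2N+1)$-round solution of measure $\delta$ and expansion at most $\e$, then it has a set of measure at most $4\delta$ and expansion at most $14\sqrt\e$.
\end{observation}

When all small sets expand, $N\le n^{O(\sqrt\e)}$ by \cite{ABS10}. So a small polynomial number of rounds certifies the \textbf{NO} case. This leads to the question:
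\begin{center}
\emph{Can $n^{o(1)}$ rounds of SA+SDP solve Small Set Expansion?}
\end{center}
A positive answer would refute the hypothesis, unless NP has algorithms running in time $\exp(n^{o(1)})$. The corresponding question for Unique Games is discussed in \cite{BGHMRS12}.

\paragraph{Our contribution.}
We show that the answer is no.

\begin{theorem}[See Theorem~\ref{thm:main} for the full version]\label{thm:intro}
For every $\e>0$ there are $\delta,c>0$ and infinitely many $n$-vertex regular graphs with the following two properties. Every set of measure at most $4\delta$ has expansion at least $1-\e$. Yet $n^c$ rounds of SA+SDP have a solution of measure $\delta$ and expansion at most $\e$.
\end{theorem}

The local distributions in Theorem~\ref{thm:intro} are exactly consistent, and the covariance matrix is exactly positive semidefinite. The bound on the size of the set continues to hold after conditioning on fewer than $n^c$ vertices. Together with Observation~\ref{obs:upper}, the theorem shows that polynomially many rounds are both necessary and sufficient.

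\paragraph{Previous lower bounds.}
Starting from the instances of Khot and Vishnoi \cite{KV05}, the works \cite{RS09,KS09} gave integrality gaps for Unique Games and related problems that survive $(\log\log n)^{\Omega(1)}$ rounds of SA+SDP. The short code of \cite{BGHMRS12} raised this to $\exp((\log\log n)^{\Omega(1)})$ rounds; see also \cite{KM13}. All of these instances are built from small set expanders. Polynomially many rounds were reached for several cut problems by Charikar, Makarychev, and Makarychev \cite{CMM09}, but without the semidefinite constraint.

\paragraph{Limitations.}
We neither prove nor refute the hypothesis, and we do not settle the complexity of approximating the $2\to4$ norm. Theorem~\ref{thm:intro} is not a sum-of-squares lower bound. In particular, we do not claim that the covariance matrix stays positive semidefinite after conditioning. Finally, our exponent $c$ is much smaller than the exponent in the upper bound.

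\subsection{A Bound on the \texorpdfstring{$2\to4$}{2-to-4} Norm for Codes}

By Observation~\ref{obs:upper}, a graph as in Theorem~\ref{thm:intro} must have a top eigenspace of dimension $n^{\Omega(1)}$. The short code reaches only $\exp((\log n)^{\Omega(1)})$, so we need different graphs. Their top eigenvectors are characters indexed by low-weight words of a code, and we control them with the following theorem. Logarithms are to base $2$, and we identify a vector in $\F^M$ with its support.

\begin{theorem}\label{thm:triangles}
There is an absolute constant $C_0$ for which the following holds. Let $1\le k\le M$ and $J\ge1$ be integers, and put $\ell=\log(2M/k)$ and $s_0=2^{C_0J^3\sqrt\ell}$. Let $B\subseteq\F^M$ consist of vectors of weight at most $k$, and suppose that
\begin{equation}\label{eq:sparse}
\parbox{0.82\textwidth}{for every integer $1\le s\le s_0$, every set of at most $sk$ coordinates contains at most $Js$ linearly independent members of $B$.}
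\end{equation}
Then for all $a,b,c\in\R^B$,
\[
\sum_{\substack{\alpha,\beta,\gamma\in B\\ \alpha+\beta+\gamma=0}}a_\alpha b_\beta c_\gamma\le 2^{Js_0}\,\norm a_2\norm b_2\norm c_2 .
\]
\end{theorem}

We apply this with $k=\Theta(M)$. There Bonami's inequality gives a factor $2^{\Theta(M)}$, while Theorem~\ref{thm:triangles} gives a constant.

\subsection{Related Works}

\paragraph{Quotients of the hypercube.}
Quotients by linear codes were studied by Khot and Naor \cite{KN06}. The works \cite{BGHMRS12,GVZ14} relate small set expanders with many large eigenvalues to locally testable codes. Our proof does not use local testability.

\paragraph{Techniques we borrow.}
Obtaining exactly consistent local distributions from a locally positive semidefinite Gaussian covariance is an idea of \cite{CMM09}. Absorbing small errors by mixing in a nearly independent solution appears in \cite{RS09}. Our rounding uses correlated sampling \cite{Hol07}, analyzed through the Hellinger distance as in \cite{Raz08,BHHRRS08}. The proof of Theorem~\ref{thm:triangles} uses the entropy formulation of Brascamp--Lieb inequalities \cite{CC09}, and the chain-rule argument for conditioning on random samples \cite{BRS11,RT12}.

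\section{Technical Overview}

\subsection{Notation and Set-Up}

Graphs may have loops and parallel edges, and we identify a graph with its normalized adjacency matrix. Norms of functions on the vertex set are expectation norms, and norms of coefficient vectors are counting norms. We write PSD for positive semidefinite, and $H$, $I$, $\KL$ for entropy, mutual information and relative entropy.

\begin{definition}\label{def:solution}
A \emph{$t$-round solution of measure $\delta$} assigns to each set $T$ of at most $t$ vertices a distribution of $(u_x)_{x\in T}\in\{0,1\}^T$. Expectations under these distributions are denoted by $\pE$. We require:
\begin{enumerate}
\item The distributions agree on common vertices, and $\pE u_x=\delta$ for all $x$.
\item The $n\times n$ matrix $(\pE u_xu_y-\delta^2)_{x,y}$ is PSD.
\item For every $|T|<t$ and every $a\in\{0,1\}^T$ of positive probability,
\[
\delta n/2\le\sum_y\pE[u_y\mid u_T=a]\le2\delta n .
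\]
\end{enumerate}
The \emph{expansion} of the solution is $\delta^{-1}\E_{(x,y)}\pE\,u_x(1-u_y)$, where $(x,y)$ is a random edge.
\end{definition}

Our solutions satisfy the third condition with $(1\pm o(1))\delta n$ in place of the two bounds.

\subsection{Constructing the Integrality Gap}

\paragraph{A graph that is locally a hypercube.}
Let $C\subseteq\F^M$ be a random linear code of rate close to $1$. The vertex set is $\F^M/C^\perp$, and one step resamples a constant number of coordinates. Since $C^\perp$ has distance close to $M/2$, the graph looks like the hypercube up to radius $\Omega(\log n)$. The hypercube with this noise has very small non-expanding sets, namely subcubes. The quotient destroys them, but we show that $n^c$ vertices are too few to notice.

\paragraph{Local and global positivity.}
Consider the kernel $e^{-\lambda\dist(x,y)}$, truncated at distance $M/10$. For every constant $\lambda>0$ it is almost PSD on each set of $n^c$ vertices, with $c$ proportional to $\lambda$. So it defines Gaussian fields locally. Once $\lambda$ exceeds a threshold $2\rho$ determined by the code, the kernel is also entrywise $n^{-\Omega(1)}$-close to a PSD matrix on all vertices.

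\paragraph{Rounding without low-degree terms.}
To produce sets of tiny measure we use about $1/\delta$ fields that vary slowly, with $\lambda=4\delta\rho$. This is far below the threshold. We round the fields with a function whose non-constant Hermite coefficients all have degree at least $1/(2\delta)$. The covariance of the rounded variables then involves only powers of the kernel that are above the threshold. A parity of signs has this property, but it is too sensitive to noise. We instead choose the hyperplanes defining the signs by correlated sampling, which makes the expansion independent of $\delta$. The remaining errors are entrywise small, and we cancel them exactly with a second, nearly independent solution.

\paragraph{Why small sets expand.}
A triangle $\alpha+\beta+\gamma=0$ splits each of its words into two parts. Suppose two triangles share a word and split it in almost the same way. Then two of the other four words almost cover the remaining two. By \eqref{eq:sparse}, this leaves only constantly many completions. It follows that the sum in Theorem~\ref{thm:triangles} is bounded if typical splittings have constant conditional probability, up to small changes.

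Suppose instead that, at the maximizer, their probability is about $2^{-h}$ for a large $h$. The same argument then gives side information of $O(h)$ bits about a word. A rank count shows that the splitting has few degrees of freedom on the coordinates that this information does not predict. On the predicted coordinates, we use optimality of the maximizer to recover the splitting from a few random samples. Altogether this describes the splitting with about $h/2$ bits, which is a contradiction.

\subsection{Open Questions}

\paragraph{Stronger hierarchies.}
Does Theorem~\ref{thm:intro} hold when the covariance matrix must remain PSD after conditioning? Does it hold for sum-of-squares of degree $n^{\Omega(1)}$? Conditioning reintroduces the low-degree terms that our rounding removes.

\paragraph{The exponent.}
Can the exponent $c$ be taken polynomial in $\e$?

\section{An Integrality Gap for Polynomially Many Rounds}

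In this section we prove the full version of Theorem~\ref{thm:intro}, assuming Theorem~\ref{thm:triangles}.

\begin{theorem}\label{thm:main}
For every $\e\in(0,1)$ there are $\delta_0,\rho>0$ and an infinite family of regular graphs such that:
\begin{enumerate}
\item Every nonempty set of measure at most $\delta_0$ has expansion at least $1-\e$.
\item For each $\delta\in\{1/2,1/4,1/8,\dots\}$, every sufficiently large graph in the family has a solution of measure $\delta$ and expansion at most $\e$ for at least $n^{\delta\rho/20}$ rounds.
\end{enumerate}
\end{theorem}

Taking $\delta\le\delta_0/4$ gives Theorem~\ref{thm:intro}.

\subsection{The Graph}

Set $\tau=(\e/100)^2$, and let $D$ be a positive integer with $e^{-\tau D/2}\le\e/2$. Let $w$ be an integer that is sufficiently large in terms of $\e$, and put $\rho=\tau/w$. For $M\to\infty$, define
\[
k=\lceil D\rho M\rceil,\qquad r=\lceil\rho M\log(1/\rho)/32\rceil,\qquad J=384D,\qquad R=M/10 .
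\]
For $z\in\F^M$ write $b(z)=1-2|z|/M$.

\begin{lemma}\label{lem:code}
For large $M$ there is a linear code $C\subseteq\F^M$ of codimension $r$ such that $|b(z)|\le\rho^{1/3}$ for all nonzero $z\in C^\perp$, and $B=\{\alpha\in C:|\alpha|\le k\}$ satisfies \eqref{eq:sparse}.
\end{lemma}

\begin{proof}
Let $C$ be the kernel of a uniformly random $r\times M$ matrix. By Hoeffding's inequality, some nontrivial combination of its rows has $|b|>\rho^{1/3}$ with probability at most $2^{r+1}e^{-\rho^{2/3}M/2}=o(1)$. Outside this event the matrix also has full rank.

Since $\ell\le\log(2/\rho)$ and $\rho$ is small, we have $es_0\le\rho^{-1/(128D)}$ and $s_0k\le M$. Also $2^{-r}\le\rho^{k/(64D)}$. Fix $s\le s_0$. There are at most $(e/\rho)^{sk}$ sets of $sk$ coordinates, and each contains at most $(es)^k$ vectors of weight at most $k$. Any $Js$ independent vectors all lie in $C$ with probability $2^{-rJs}$. Hence \eqref{eq:sparse} fails for this $s$ with probability at most
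\[
(e/\rho)^{sk}\bigl((es)^k2^{-r}\bigr)^{Js}\le(e/\rho)^{sk}\rho^{3sk}=(e\rho^2)^{sk}.
\]
The sum over $s$ is $o(1)$.
\end{proof}

The graph $G$ has vertex set $\F^M/C^\perp$, so $n=2^{M-r}$. A random neighbor is obtained by repeating the following $w$ times: pick a uniform coordinate and add a uniform bit to it. The eigenvectors are the characters $\chi_\alpha$ for $\alpha\in C$, with eigenvalues $(1-|\alpha|/M)^w$.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:main}]
Let $\Lambda_0$ be an upper bound on $2^{Js_0}$ that depends only on $\e$. Let $S$ have measure $\nu$, and let $f$ be the projection of $1_S$ onto the characters of weight at most $k/2$. The Fourier supports of $f$ and $f^2$ lie in $B$. Theorem~\ref{thm:triangles} gives
\[
\norm f_4^4=\E[f\cdot f\cdot f^2]\le\Lambda_0\norm f_2^2\norm f_4^2,
\]
so $\norm f_4\le\Lambda_0^{1/2}\norm f_2$. By H\"older's inequality $\norm f_2^2=\iprod{1_S,f}\le\nu^{3/4}\norm f_4$, and therefore $\norm f_2^2\le\Lambda_0\nu^{3/2}$. Characters of weight above $k/2$ have eigenvalue at most $e^{-\tau D/2}\le\e/2$. Thus $1-\Phi(S)\le\Lambda_0\sqrt\nu+\e/2$, and we may take $\delta_0=(\e/2\Lambda_0)^2$.
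\end{proof}

\subsection{Local and Global Positivity}

For vertices $x,y$, a \emph{lift} is an element of the coset $x+y$. Let $\dist(x,y)$ be the smallest weight of a lift. Nonzero words of $C^\perp$ have weight more than $4R$, so at most one lift has weight at most $2R$. Define
\[
E_\lambda(x,y)=e^{-\lambda\dist(x,y)}\cdot1[\dist(x,y)\le R].
\]

\begin{lemma}\label{lem:local}
For $\lambda>0$, the restriction of $E_\lambda$ to any set $T$ of at most $t$ vertices has smallest eigenvalue at least $-t^3e^{-\lambda R}$.
\end{lemma}

\begin{proof}
Mark each coordinate independently with probability $1-e^{-\lambda}$. For $x,y\in T$, write $x\sim y$ if they have a lift of weight at most $R$ with no marked coordinate. The $0/1$ matrix of this relation has expectation $E_\lambda$.

Except with probability $t^2e^{-\lambda R}$, no pair in $T$ has an unmarked lift of weight in $(R,2R]$. In that case $\sim$ is transitive, because the sum of two unmarked lifts of weight at most $R$ is an unmarked lift of weight at most $2R$. The matrix of an equivalence relation is PSD. In the remaining case the matrix has norm at most $t$.
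\end{proof}

\begin{lemma}\label{lem:global}
For large $M$ and every $\lambda\ge2\rho$, there is a PSD matrix $K_\lambda$ on all vertices with $|K_\lambda(x,y)-E_\lambda(x,y)|\le e^{-\rho M/10}$ for all $x,y$.
\end{lemma}

\begin{proof}
Let $N$ be Poisson with mean $\lambda M/2\ge\rho M$, so that $\E\,b(z)^N=e^{-\lambda|z|}$. Put
\[
\varphi(z)=\E\bigl[b(z)^N\,1[N\ge\rho M/2]\bigr],\qquad K_\lambda(x,y)=\sum_{z\in x+y}\varphi(z).
\]
The function $b$ is an average of characters, so $\varphi$ has nonnegative Fourier coefficients. The Fourier coefficients of its sum over cosets are $|C^\perp|\hat\varphi(\alpha)$ for $\alpha\in C$. Hence $K_\lambda$ is PSD. We have the two estimates
\[
|\varphi(z)-e^{-\lambda|z|}|\le e^{-\rho M/8},\qquad|\varphi(z)|\le|b(z)|^{\rho M/2},
\]
the first by the Poisson lower tail bound.

Call a lift $z$ \emph{biased} if $|b(z)|\ge2\rho^{1/6}$. Viewed as unit vectors in $\{\pm M^{-1/2}\}^M$, distinct lifts have inner product at most $\rho^{1/3}$ in absolute value. If there are $q$ biased lifts, their Gram matrix has norm at most $1+q\rho^{1/3}$. Testing against the normalized all-ones vector gives $4q\rho^{1/3}\le1+q\rho^{1/3}$, so $q\le\rho^{-1/3}$.

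A lift of weight at most $R$ is biased, and there is at most one. By the first estimate, the biased lifts contribute $E_\lambda(x,y)$ up to an error of $\rho^{-1/3}(e^{-\rho M/8}+e^{-2\rho R})$. By the second estimate and $2\rho^{1/6}\le\rho^{1/8}$, the other lifts contribute at most $2^r\rho^{\rho M/16}\le2\rho^{\rho M/32}$ in absolute value. For small $\rho$ and large $M$, the total error is below $e^{-\rho M/10}$.
\end{proof}

\subsection{Rounding Without Low-Degree Terms}

Two standard Gaussian vectors are \emph{$\sigma$-correlated} if their pairs of corresponding coordinates are independent and jointly Gaussian with correlation $\sigma$.

\begin{lemma}\label{lem:round}
Let $\delta=2^{-q}$ with $q\ge1$, and let $m=2^q-1$. There is a random function $F:(\R^3)^m\to\{0,1\}$ with the following properties, where $g,g'$ are $\sigma$-correlated, $0\le\sigma\le1$, and independent of $F$.
\begin{enumerate}
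\item Almost surely, $\E_gF(g)=\delta$.
\item $\E\,F(g)F(g')-\delta^2=\sum_{d\ge1/(2\delta)}c_d\sigma^d$, where $c_d\ge0$ and $\sum_dc_d=\delta(1-\delta)$.
\item $\E\,F(g)(1-F(g'))\le20\,\delta\sqrt{m(1-\sigma)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Index the blocks $g_a\in\R^3$ by the nonzero $a\in\F^q$, and put $\bar g_a=g_a/|g_a|$. The randomness of $F$ is an infinite sequence of independent uniform pairs $(\omega,s)\in(S^2)^m\times[0,1]$. The input $g$ \emph{accepts} a pair if $s\le\prod_a\iprod{\bar g_a,\omega_a}^2$. Using the first accepted pair, define
\[
\lab(g)=\sum_{a:\ \iprod{g_a,\omega_a}<0}a\ \in\F^q,\qquad F(g)=1[\lab(g)=0].
\]

\paragraph{The Hermite expansion.}
Negating one block $g_a$ does not change the accepted pairs, and it adds $a$ to the label. We have $F=\delta\sum_{\xi\in\F^q}(-1)^{\xi\cdot\lab}$. The term of a nonzero $\xi$ is odd in each block $g_a$ with $\xi\cdot a=1$, and there are $1/(2\delta)$ such blocks. So $F-\delta$ has no Hermite coefficient of degree below $1/(2\delta)$. The first two claims follow, with $c_d$ the expected Hermite weight of $F$ in degree $d$.

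\paragraph{Stability.}
Fix $g,g'$. With respect to the uniform probability measure on $(S^2)^m$, consider the densities
\[
f_g(\omega)=\prod_a3\iprod{\bar g_a,\omega_a}^2,\qquad p_g(\omega)=\prod_a6\max\{\iprod{\bar g_a,\omega_a},0\}^2 .
\]
Let $\Delta$ be the total variation distance between $p_g$ and $p_{g'}$. By symmetry under sign changes, the integral of $\min(f_g,f_{g'})$ over those $\omega$ for which $g$ and $g'$ produce the same signs equals $\int\min(p_g,p_{g'})=1-\Delta$. In particular $\int\max(f_g,f_{g'})\le1+\Delta$. So with probability at least $(1-\Delta)/(1+\Delta)$, the first pair accepted by either input is accepted by both and gives the same signs. The labels therefore differ with probability at most $2\Delta$. Squared Hellinger distance is subadditive over products, which gives
\[
\Delta^2\le\int(\sqrt{p_g}-\sqrt{p_{g'}})^2\le\sum_a6\,\E_{\omega_a}\iprod{\bar g_a-\bar g_a',\omega_a}^2=2\sum_a|\bar g_a-\bar g'_a|^2 .
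\]

Now $|\bar g_a-\bar g_a'|\le4|g_a-g_a'|/|g_a+g_a'|$, and the numerator and denominator are independent. In three dimensions $\E|g_a-g_a'|^2=6(1-\sigma)$ and $\E|g_a+g_a'|^{-2}=1/(2+2\sigma)$. Hence $\E\Delta^2\le96m(1-\sigma)$, and the labels differ with probability at most $20\sqrt{m(1-\sigma)}$. Finally, negating $g_a$ and $g_a'$ together preserves their joint law and shifts both labels by $a$. So, given that the labels differ, $\lab(g)$ is uniform. This proves the third claim.
\end{proof}

\subsection{The Fractional Solution}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:main}]
Put $\lambda=4\delta\rho$ and $t=\lfloor e^{\delta\rho M/20}\rfloor$. For large $M$ we have $t\ge n^{\delta\rho/20}$. We construct two consistent families of local distributions and mix them.

\paragraph{The main component.}
Let
\[
\Sigma=\frac{tE_\lambda+\mathrm{Id}}{t+1}.
\]
This matrix has unit diagonal. Since $t^3e^{-\lambda R}\le1/t$, Lemma~\ref{lem:local} shows that it is PSD on every set $T$ of at most $t$ vertices. For such a $T$, draw $3m$ independent Gaussian vectors with covariance $\Sigma|_T$. They give a point $g(x)\in(\R^3)^m$ for each $x\in T$. Draw $F$ from Lemma~\ref{lem:round} independently, and set $u_x=F(g(x))$. These distributions are consistent, because $\Sigma$ does not depend on $T$.

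Their covariance matrix is $A_1=\sum_{d\ge1/(2\delta)}c_d\Sigma^{\circ d}$, where the entrywise power $\Sigma^{\circ d}$ is a convex combination of $E_{d\lambda}$ and $\mathrm{Id}$. Every $d$ in this sum has $d\lambda\ge2\rho$. By Lemma~\ref{lem:global}, there is thus a symmetric matrix $X$ such that
\[
A_1+X\succeq0,\qquad\max_{x,y}|X(x,y)|\le e^{-\rho M/10}.
\]
Adjacent vertices have distance at most $w$, so they satisfy $m(1-\Sigma(x,y))\le(\lambda w+1/t)/\delta=4\tau+o(1)$. This component therefore has expansion at most $40\sqrt\tau+o(1)=0.4\e+o(1)$.

\paragraph{The correction.}
Put $\eta=\e/2$ and $c_{xy}=(1-\eta)X(x,y)/\eta$. On a set $T$, take the distribution with density
\[
1+\sum_{\{x,y\}\subseteq T,\ x\ne y}c_{xy}\frac{(u_x-\delta)(u_y-\delta)}{\delta^2(1-\delta)^2}
\]
with respect to independent Bernoulli$(\delta)$ variables. Since $t^2e^{-\rho M/10}=o(1)$, the density is $1+o(1)$ everywhere. Averaging out one variable removes exactly the terms that contain it, so these distributions are consistent. They have means $\delta$. Their covariance matrix $A_2$ has diagonal entries $\delta(1-\delta)$ and off-diagonal entries $c_{xy}$.

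\paragraph{The mixture.}
Use the main component with probability $1-\eta$ and the correction with probability $\eta$. The covariance matrix of the mixture is
\[
(1-\eta)A_1+\eta A_2=(1-\eta)(A_1+X)+\operatorname{diag}\bigl(\eta\delta(1-\delta)-(1-\eta)X(x,x)\bigr),
\]
which is PSD for large $M$. The expansion is at most $0.4\e+\eta+o(1)\le\e$.

It remains to check the size constraint, and it suffices to do so in each component. In the correction, the densities on $T$ and $T\cup\{y\}$ are both $1+o(1)$. So $\pE[u_y\mid u_T=a]=\delta+o(1)$ for all $y\notin T$. In the main component, suppose $y$ has distance more than $R$ from $T$. Then $g(y)$ is independent of $F$ and of the fields on $T$, so $\pE[u_y\mid u_T=a]=\delta$. At most $t\,2^{0.47M}=o(n)$ vertices lie within distance $R$ of $T$. In both components, the conditional size is thus $(1\pm o(1))\delta n$.
\end{proof}

\section{Bounding the \texorpdfstring{$2\to4$}{2-to-4} Norm}

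In this section we prove Theorem~\ref{thm:triangles}. The notation is independent of the previous section. We use two standard facts. The first is data processing for an event, and the second is the variational formula for mutual information.

\begin{fact}\label{fact:event}
If an event has probability at most $1/\Gamma<1$ under $\nu'$, then its probability under $\nu$ is at most $(\KL(\nu\|\nu')+1)/\log\Gamma$.
\end{fact}

\begin{fact}\label{fact:ratio}
If the law of $X$ given $(Y,Z)$ is pointwise at most $2^b$ times a law that depends only on $Z$, then $I(X;Y\mid Z)\le b$.
\end{fact}

\subsection{The Maximizer}

A \emph{triangle} is a triple $T=(\alpha,\beta,\gamma)\in B^3$ with sum zero. Every coordinate lies in zero or two of its words. In particular, $\alpha$ is the disjoint union of
\[
P=\alpha\cap\gamma\qquad\text{and}\qquad Q=\alpha\cap\beta .
\]
Let $\Lambda$ be the norm of the trilinear form in Theorem~\ref{thm:triangles}. We may assume $\Lambda\ge1$. By a theorem of Banach \cite{Ban38}, a symmetric trilinear form on a Euclidean space attains its norm at three equal unit vectors $v$. The coefficients of our form are nonnegative, so we may take $v\ge0$. Optimality in the first argument gives $\sum_{\beta+\gamma=\alpha}v_\beta v_\gamma=\Lambda v_\alpha$. Hence
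\[
\mu(\alpha,\beta,\gamma)=v_\alpha v_\beta v_\gamma/\Lambda
\]
is a symmetric probability distribution on triangles, and each word has marginal $v^2$.

A \emph{sample} of a set $X$ with $|X|\le k$ equals each element of $X$ with probability $1/k$, and equals a dummy symbol $\bot$ otherwise. Given $T$, samples of $P,Q,\beta,\gamma$ are always drawn independently of each other and of everything else. We record two bounds.
\begin{enumerate}
\item[(S1)] The law of a sample of a subset of $\alpha$ is at most twice a law that depends only on $\alpha$. Take the even mixture of $\bot$ and a sample of $\alpha$. The same holds for $\beta$ and $\gamma$.
\item[(S2)] The law of any sample is at most $2^\ell=2M/k$ times a fixed law. Take the even mixture of $\bot$ and a uniform coordinate.
\end{enumerate}

The next lemma is where we use that $v$ is a global maximizer.

\begin{lemma}\label{lem:opposite}
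Let $\cG$ be a set of triangles with $\mu(\cG)=p>0$, and let $T\sim\mu(\cdot\mid\cG)$. If $V$ consists of $b$ samples of $Q$, then $I(V;\gamma)\le2b+2\log(1/p)$. The same holds with $(P,\beta)$ in place of $(Q,\gamma)$.
\end{lemma}

\begin{proof}
Let $\nu$ be a distribution on the support of $\mu$, with marginals $\nu_1,\nu_2,\nu_3$. Evaluate the trilinear form at the unit vectors $\sqrt{\nu_i}$. By Jensen's inequality,
\[
\log\Lambda\ge\E_\nu\log\frac{\sqrt{\nu_1(\alpha)\nu_2(\beta)\nu_3(\gamma)}}{\nu(T)}=\log\Lambda-\KL(\nu\|\mu)+\frac12\sum_i\KL(\nu_i\|v^2).
\]
Apply this to the law of $T$ given $V$ and average over $V$. We obtain
\[
I(V;\alpha)+I(V;\beta)+I(V;\gamma)\le2I(V;T)+2\log(1/p).
\]
Since $Q\subseteq\alpha$, (S1) and Fact~\ref{fact:ratio} give $I(V;T)-I(V;\alpha)=I(V;T\mid\alpha)\le b$. Since $Q\subseteq\beta$, also $I(V;T)-I(V;\beta)\le b$. The claim follows.
\end{proof}

\paragraph{Parameters.}
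Set
\[
j=100J,\qquad\kappa=1/j,\qquad\zeta=\kappa/200,\qquad\log\Gamma=100j\sqrt\ell/\zeta .
\]
The marginals $\pi(x)=\mu(x\in\alpha)$ of the coordinates sum to at most $k$. So there is $\theta=\Gamma^{-4i}$ with $1\le i\le1/\zeta$ such that
\begin{equation}\label{eq:gap}
\sum_{x:\ \theta/\Gamma^4\le\pi(x)<\theta}\pi(x)\le\zeta k .
\end{equation}
Let $Z=\{x:\pi(x)\ge\theta\}$, so that $|Z|\le k/\theta$. Let $L=\lceil1/\theta\rceil+j\le3/\theta$. We choose $C_0$ so that $3L\le9\Gamma^{4/\zeta}\le s_0$. Thus \eqref{eq:sparse} is available for all $s\le3L$.

\subsection{Predicting Coordinates from Samples}

Let $X$ be one of $P,Q,\beta,\gamma$, and let $x_1,x_2,\dots$ be samples of $X$. For $s\ge0$, define
\[
Y_s^X(\vartheta)=\bigl\{x:\ \Pr\nolimits_\mu[x\in X\mid x_1,\dots,x_s]\ge\vartheta\bigr\}.
\]
This set is a fixed function of the samples, and it has size at most $k/\vartheta$. We use the same function when $T$ has a law other than $\mu$. On sequences of probability zero we take the set to be empty.

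\begin{lemma}\label{lem:predict}
Let $T\sim\mu(\cdot\mid\cG)$, where $\mu(\cG)=p>0$. Let $V$ be jointly distributed with $T$, and let $A$ be a set determined by $V$ with $|A|\le k/\vartheta$. Suppose that
\[
I(V;x_1,\dots,x_b)+\log(1/p)\le99j\sqrt\ell\cdot b
\]
for some $b\ge1$. Then there is $0\le s<b$ with $\E\,|(X\cap A)\setminus Y_s^X(\vartheta/\Gamma)|\le\zeta k$.
\end{lemma}

\begin{proof}
Compare the law of the $b$ samples given $V$ with their law under $\mu$. The average relative entropy is at most the left-hand side of the hypothesis. By the chain rule, there is $s<b$ for which the law of $x_{s+1}$ given $(V,x_1,\dots,x_s)$ has average relative entropy at most $99j\sqrt\ell$ from the $\mu$-law of $x_{s+1}$ given $(x_1,\dots,x_s)$. Under the latter law, $x_{s+1}$ falls in $A\setminus Y_s^X(\vartheta/\Gamma)$ with probability at most $|A|\vartheta/(\Gamma k)\le1/\Gamma$. By Fact~\ref{fact:event}, its actual probability of doing so is at most $100j\sqrt\ell/\log\Gamma=\zeta$. That probability is $1/k$ times the expectation in the lemma.
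\end{proof}

For $X\in\{\beta,\gamma\}$, let $Y_*^X=\bigcup_{s\ge0}Y_s^X(\theta/\Gamma^3)$, and define
\[
\Xi=|(Q\cap Y_*^\gamma)\setminus Z|+|(P\cap Y_*^\beta)\setminus Z| .
\]

\begin{lemma}\label{lem:xi}
$\E_\mu\Xi\le4\zeta k$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound the first term by $2\zeta k$. The conditional probabilities defining $Y_s^\gamma$ are nonnegative martingales in $s$. Doob's maximal inequality therefore gives $\E_\mu|Y_*^\gamma|\le\Gamma^3k/\theta$.

Let $x$ be one sample of $Q$. By data processing and Lemma~\ref{lem:opposite}, $I(x;Y_*^\gamma)\le I(x;\gamma)\le2$. Consider the event that $x\in Y_*^\gamma$ and $\pi(x)<\theta/\Gamma^4$. If $x$ and $Y_*^\gamma$ were independent, it would have probability at most $1/\Gamma$. By Fact~\ref{fact:event}, it has probability at most $3/\log\Gamma\le\zeta$. So coordinates with $\pi(x)<\theta/\Gamma^4$ contribute at most $\zeta k$. The other coordinates outside $Z$ contribute at most $\zeta k$ by \eqref{eq:gap}.
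\end{proof}

\subsection{Splittings of a Word}

Two triangles $(\alpha,\beta,\gamma)$ and $(\alpha,\beta',\gamma')$ are \emph{close at $\alpha$} if $\alpha\cap\gamma$ and $\alpha\cap\gamma'$ differ in at most $\kappa k$ coordinates outside $Z$. Using $\beta,\beta'$ instead gives the same notion. The \emph{popularity} of $T$ at $\alpha$ is the probability that a triangle drawn from $\mu(\cdot\mid\alpha)$ is close to $T$ at $\alpha$. We define closeness and popularity at the other two positions in the same way. The \emph{level} of $T$ is the largest of the three values of $\log(1/\text{popularity})$. It is finite on the support of $\mu$, and it does not change when the words are permuted.

\begin{lemma}\label{lem:cover}
Let $\cG$ be a permutation-invariant set of triangles of level at most $h$, with $\mu(\cG)=p>0$. There is a random word $V\in B$, jointly distributed with $T\sim\mu(\cdot\mid\cG)$, such that $|\gamma\setminus(\alpha\cup V\cup Z)|\le\kappa k$ always holds and
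\[
I(\alpha;V)\le h+\log(1/p)+2JL-2\log\Lambda .
\]
\end{lemma}

\begin{proof}
Given $T$, draw $T'=(\alpha',\beta,\gamma')$ from $\mu(\cdot\mid\beta)$, conditioned on being close to $T$ at $\beta$. Put $V=\gamma'$. Since $\gamma\setminus\alpha=\beta\cap\gamma$, the first claim follows from closeness.

The joint law $\nu$ of $(T,T')$ satisfies
\[
\nu(T,T')\le\frac{2^h}p\,\mu(T)\,\mu(T'\mid\beta)=\frac{2^h}{p\Lambda^2}\,v_\alpha v_\gamma v_{\alpha'}v_{\gamma'} .
\]
It is invariant under exchanging $(\alpha,\alpha')$ with $(\gamma,\gamma')$. So $\E\log(v_\gamma v_{\alpha'})=\E\log(v_\alpha v_{\gamma'})$. As $v^2$ is a probability vector, we have $-\E\log v_\alpha^2\ge H(\alpha)$, and likewise for $\gamma'$. Taking expected logarithms above gives
\begin{equation}\label{eq:entropy}
H(T,T')\ge H(\alpha)+H(\gamma')+2\log\Lambda-h-\log(1/p).
\end{equation}

Fix $(\alpha,\gamma')$. The set $U=\alpha\cup\gamma'\cup Z$ has size at most $Lk$, and each possible $\gamma$ has at most $\kappa k$ coordinates outside $U$. Any $2JL+1$ such words lie in a set of size at most $Lk+(2JL+1)\kappa k\le2Lk$. By \eqref{eq:sparse} they are linearly dependent. So there are at most $2^{2JL}$ possible values of $\gamma$. The triple $(\alpha,\gamma',\gamma)$ determines both triangles, and hence $H(T,T')\le H(\alpha,\gamma')+2JL$. Combining this with \eqref{eq:entropy} proves the lemma.
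\end{proof}

In the setting of Lemma~\ref{lem:cover}, draw $\alpha$, and then draw $j$ conditionally independent copies $(T_i,V_i)$ of $(T,V)$ given $\alpha$. Write $T_i=(\alpha,\beta_i,\gamma_i)$, $P_i=\alpha\cap\gamma_i$ and $W=(V_1,\dots,V_j)$. Define
\begin{equation}\label{eq:A}
A=\Bigl\{x:\ \Pr[x\in\gamma_1\cup\dots\cup\gamma_j\mid W]\ge\frac\zeta{2L}\Bigr\}.
\end{equation}
Then $|A|\le2jLk/\zeta\le\Gamma k/\theta$. In the next lemma, sums of sets are taken over $\F$.

\begin{lemma}\label{lem:rank}
With probability at least $0.94$, there is $S\subseteq\{1,\dots,j-1\}$ such that
\[
\Bigl|\Bigl(P_j+\sum_{i\in S}P_i\Bigr)\setminus A\Bigr|\le\zeta k .
\]
\end{lemma}

\begin{proof}
Call an index $i$ \emph{isolated} if $\sum_{i'\in S'}P_{i'}$ has more than $\zeta k$ coordinates outside $A$ for every $S'\subseteq\{1,\dots,j\}$ that contains $i$. The set $A$ is a symmetric function of $V_1,\dots,V_j$. So all indices are isolated with the same probability $q$, and we must show $q\le0.06$.

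Given $W$, draw $L$ independent copies of $(\alpha,T_1,\dots,T_j)$ from their conditional law. By Lemma~\ref{lem:cover}, the $jL$ resulting words $\gamma_i$ lie in a set of size at most
\[
|Z|+jk+Lk+jL\kappa k\le3Lk .
\]
By \eqref{eq:sparse}, their rank is at most $3JL$.

Call a copy \emph{clean} if at most $\zeta k$ coordinates of its set $\alpha\setminus A$ lie in a word $\gamma_i$ of another copy. Given $W$ and the copy itself, the expected number of such coordinates is at most $\zeta k/2$ by \eqref{eq:A}. So the copy is clean with conditional probability at least $1/2$.

Select the words $\gamma_i$ that have an isolated index in a clean copy. We claim that they are linearly independent. Otherwise, take a nonempty sum of them that vanishes, and a copy that contributes a nonempty set $S'$ of indices. Restricted to that copy's $\alpha$, its contribution is $\sum_{i\in S'}P_i$. This has more than $\zeta k$ coordinates outside $A$, and the other copies can cancel at most $\zeta k$ of them. The claim follows. Taking expectations gives $qjL/2\le3JL$, so $q\le0.06$.
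\end{proof}

\subsection{Proof of Theorem~\ref{thm:triangles}}

Put $h_0=2JL$. For $h\ge h_0$, let $\cG_h$ be the set of triangles with level in $(h,2h]$. The main step is the following lemma.

\begin{lemma}\label{lem:level}
If $h\ge h_0$ and $\mu(\cG_h)\ge1/h$, then $\E_\mu[\Xi\mid\cG_h]\ge20\zeta k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:triangles}]
Consider the disjoint classes $\cG_h$ for $h=h_0,2h_0,4h_0,\dots$. Those with mass below $1/h$ have total mass at most $2/h_0\le1/4$. By Lemmas~\ref{lem:xi} and~\ref{lem:level}, the others have total mass at most $1/5$. So the triangles of level at most $h_0$ have mass at least $1/2$. Apply Lemma~\ref{lem:cover} to them. Mutual information is nonnegative, so $2\log\Lambda\le h_0+1+2JL$. Thus $\log\Lambda\le3JL\le Js_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
Let $p=\mu(\cG_h)\ge1/h$. Construct $(T_i,V_i)$, $W$ and $A$ as above with $\cG=\cG_h$, and let $T=T_j$. Lemma~\ref{lem:cover} gives $I(\alpha;V_i)\le2h+\log h+h_0\le4h$. The $V_i$ are independent given $\alpha$, so $I(\alpha;W)\le4jh$. Put
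\[
b_1=\lfloor h/(8\sqrt\ell)\rfloor,\qquad b_2=\lfloor h/(8\ell)\rfloor .
\]
Since $h\ge\Gamma^4$, we have
\[
b_1\ge\frac h{16\sqrt\ell},\qquad b_2\ge\frac h{16\ell},\qquad3\log h\le\frac h{2\sqrt\ell},\qquad h\,2^{j-h/2}\le0.01 .
\]

\paragraph{Replacing $W$ by samples of the two parts.}
By (S1), the mutual information between $W$ and $b_1$ samples of $Q$ is at most $I(W;\alpha)+b_1$. Also $4jh+b_1+\log h\le99j\sqrt\ell\,b_1$. So Lemma~\ref{lem:predict} applies to $A$ with $\vartheta=\theta/\Gamma$, and the same is true for $P$. We obtain sets $Y^Q$ and $Y^P$ of size at most $\Gamma^2k/\theta$. They are determined by fewer than $b_1$ samples of $Q$ and of $P$ respectively, and
\begin{equation}\label{eq:first}
\E\,|(Q\cap A)\setminus Y^Q|\le\zeta k,\qquad\E\,|(P\cap A)\setminus Y^P|\le\zeta k .
\end{equation}

\paragraph{Passing to samples of the other two words.}
By Lemma~\ref{lem:opposite}, the samples that determine $Y^Q$ have mutual information at most $2b_1+2\log h$ with $\gamma$, and hence with any samples of $\gamma$. Also $2b_1+3\log h\le h/\sqrt\ell\le16\sqrt\ell\,b_2$. So Lemma~\ref{lem:predict} applies to the set $Y^Q$, with $X=\gamma$ and $\vartheta=\theta/\Gamma^2$. The same is true for $Y^P$ and $\beta$. We obtain sets $Y^\gamma\subseteq Y_*^\gamma$ and $Y^\beta\subseteq Y_*^\beta$. They are determined by fewer than $b_2$ samples of $\gamma$ and of $\beta$ respectively, and
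\begin{equation}\label{eq:second}
\E\,|(\gamma\cap Y^Q)\setminus Y^\gamma|\le\zeta k,\qquad\E\,|(\beta\cap Y^P)\setminus Y^\beta|\le\zeta k .
\end{equation}

\paragraph{An estimate of the splitting.}
Put $\hat P=Y^P\setminus Y^\beta$ and $\hat Q=Y^Q\setminus Y^\gamma$. For $S\subseteq\{1,\dots,j-1\}$, write $P_S=\sum_{i\in S}P_i$ and
\[
\tilde P_S=\alpha\cap\bigl(\hat P\cup(P_S\setminus\hat Q)\bigr).
\]
Let $N$ be the sum of the four cardinalities in \eqref{eq:first} and \eqref{eq:second}. We claim that
\begin{equation}\label{eq:error}
|(P+\tilde P_S)\setminus Z|\le|(P+P_S)\setminus A|+N+\Xi .
\end{equation}
Indeed, let $x\in\alpha\setminus Z$ be a coordinate on which $P$ and $\tilde P_S$ differ. If $x\in P\cap\hat Q$ or $x\in Q\cap\hat P$, it is counted in \eqref{eq:second}. Otherwise $x$ lies in neither $\hat P$ nor $\hat Q$, and so $x\in P+P_S$. If $x\notin A$, it is counted in the first term. If $x\in P\cap A$, then $x\notin\hat P$ means that $x\notin Y^P$ or $x\in Y^\beta$. So $x$ is counted in \eqref{eq:first} or in $\Xi$. The case $x\in Q\cap A$ is symmetric.

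\paragraph{The estimate must often be wrong.}
Call $T$ \emph{unpopular} if its popularity at $\alpha$ is below $2^{-h}$. Since $\cG_h$ is permutation-invariant, this happens with probability at least $1/3$. Fix $S$, and consider the event
\begin{equation}\label{eq:event}
T\text{ is unpopular and }|(P+\tilde P_S)\setminus Z|\le\kappa k/2 .
\end{equation}
The set $\tilde P_S$ is a function of $\alpha$, of $P_1,\dots,P_{j-1}$, and of the samples used above. It does not use $W$. We compare the actual experiment with a reference experiment, in which $T\sim\mu$ and all the other inputs of $\tilde P_S$ are generated from $\alpha$ alone. The sets $P_1,\dots,P_{j-1}$ are already independent of $T$ given $\alpha$. For the samples we use the laws in (S1) and (S2). The density of the actual experiment with respect to the reference experiment is at most
\[
p^{-1}\,2^{2b_1}\,2^{2\ell b_2}\le h\,2^{h/2}.
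\]

In the reference experiment, fix $\alpha$ and $\tilde P_S$. Then $T\sim\mu(\cdot\mid\alpha)$. The triangles satisfying \eqref{eq:event} are pairwise close at $\alpha$, and they are unpopular. So their total probability is below $2^{-h}$. By a union bound over $S$, the actual probability that \eqref{eq:event} holds for some $S$ is at most $h\,2^{j-h/2}\le0.01$.

Together with Lemma~\ref{lem:rank}, this shows that with probability at least $1/3-0.01-0.06\ge1/4$ there is an $S$ with
\[
|(P+P_S)\setminus A|\le\zeta k\qquad\text{and}\qquad|(P+\tilde P_S)\setminus Z|>\kappa k/2=100\zeta k .
\]
On this event, \eqref{eq:error} gives $N+\Xi\ge99\zeta k$. Since $\E N\le4\zeta k$, we conclude that $\E\,\Xi\ge20\zeta k$.
\end{proof}

\appendix

\section{Rounding on Graphs with Few Large Eigenvalues}\label{app:upper}

We prove Observation~\ref{obs:upper}, following \cite{BRS11,GS11}. We use the column selection theorem of \cite{GS12} in the following form. Every finite family of vectors has a subfamily of at most $2N-1$ vectors whose span approximates the family within twice the total squared error of the best $N$-dimensional subspace.

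\begin{proof}
Choose vectors $z_x$ with $\iprod{z_x,z_y}=\pE u_xu_y$. Then $\sum_{x,y}(\mathrm{Id}-G)_{xy}\iprod{z_x,z_y}\le\e\delta n$. Outside the top $N$ eigenvectors of $G$, the matrix $\mathrm{Id}-G$ is at least $\sqrt\e$. So the vectors $z_x$ have total squared distance at most $\sqrt\e\,\delta n$ from some $N$-dimensional subspace. Choose $T$ with $|T|\le2N-1$ such that their total squared distance from the span of $(z_x)_{x\in T}$ is at most $2\sqrt\e\,\delta n$.

Draw $u_T$ from its local distribution, and put $f(y)=\pE[u_y\mid u_T]$ and $S=\{y:f(y)>1/2\}$. The size constraint gives $|S|\le4\delta n$. Conditional expectation predicts at least as well as any linear function of $u_T$, so $\E\sum_yf(y)(1-f(y))\le2\sqrt\e\,\delta n$. Hence $\sum_y\Pr[u_y\ne1_S(y)]\le4\sqrt\e\,\delta n$. Using the local distributions on $T\cup\{x,y\}$, we get
\[
\E\sum_{x\in S,\,y\notin S}G_{xy}\le(\e+8\sqrt\e)\,\delta n,\qquad\E|S|\ge(1-4\sqrt\e)\,\delta n .
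\]
For $\e\le1/100$ the ratio of these bounds is below $14\sqrt\e$. So some outcome gives a nonempty set $S$ with $\Phi(S)\le14\sqrt\e$.
\end{proof}

\end{document}
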